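\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{a4wide}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Div}{\mathrm{Div}^0}
\newcommand{\res}{\mathrm{res}}
\newcommand{\sys}{\mathrm{sys}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\dv}{\mathrm{div}}
\renewcommand{\Im}{\mathrm{Im}\,}
\renewcommand{\Re}{\mathrm{Re}\,}
\newcommand{\eps}{\epsilon}
\newcommand{\ol}{\overline}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
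\newtheorem{Proposition}[Theorem]{Proposition}

\begin{document}
\title[Siegel-Veech constants for orbit closures]{Relative periods and Siegel-Veech constants for arbitrary orbit closures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a formula, valid on every $\GL^+(2,\R)$-orbit closure of translation surfaces, for weighted counts of saddle connections whose endpoints can move relative to each other. Its main term depends only on the dimension of the orbit closure. When there is one relative period, we show that the resulting Siegel-Veech constant is a totally positive element of the field of definition, and we give a sharp bound for the trace of its inverse in terms of the rank.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Statement of the main results}
Siegel-Veech constants measure the quadratic growth of the number of cylinders and saddle connections on the generic surface of an orbit closure. For cylinders weighted by area, the formula of Eskin-Kontsevich-Zorich~\cite{EKZ14} relates the constant to the Hodge bundle, and it holds on every orbit closure.

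Saddle connections with distinct endpoints have been treated one family at a time: strata \cite{EMZ03, CMSZ20}, strata of quadratic differentials \cite{Gou15}, torus covers \cite{EMS03}, eigenforms in genus two \cite{Bai10}, and Prym eigenforms in $\Omega\cM_3(2,2)^{\rm odd}$ \cite{Ng25, Ng26}. Once the configurations are added up, the answers are strikingly simple. For non-square discriminants, Bainbridge's constants give $\frac{27}{8}+\frac58=4$ and Nguyen's give $\frac{25}{9}+3+\frac29=6$. For two zeros of orders $m_1,m_2$ in a stratum, Chen-M\"oller-Sauvaget-Zagier obtain $(m_1+1)(m_2+1)$. The purpose of this paper is to prove the general law behind these numbers. No volume is computed, and no classification of orbit closures is used.

Let $\cN$ be a $\GL^+(2,\R)$-orbit closure in $\Omega\cM_g(m_1,\dots,m_n)$. The zeros $\Sigma=\{z_1,\dots,z_n\}$ are labeled, and marked points ($m_i=0$) are allowed. Put $\theta_i:=m_i+1$. In period coordinates $\cN$ is modeled on $V\otimes\C$ for a subspace $V\subset H^1(X,\Sigma;\R)$. Let $H$ be the image of $V$ in $H^1(X,\R)$, and $Z$ the kernel of $V\to H$. We write
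$$
\dim H=2r,\qquad \dim Z=k,\qquad N:=\dim_\C\cN=2r+k.
$$
The numbers $r$ and $k$ are the {\em rank} and the {\em rel} of $\cN$. An element $v\in Z$ is a vector $(v_1,\dots,v_n)$ of velocities of the zeros, defined up to a common constant. It pairs with the space $\Div$ of real divisors $D=\sum D_iz_i$ of degree zero by $D\cdot v:=\sum D_iv_i$. Let $\nu$ be the affine probability measure on the locus $\cN_1$ of surfaces of area one.

A saddle connection $\gamma$ defines a linear form $\ell_\gamma$ on $V$. If $\ell_\gamma$ does not vanish on $Z$, the union $\Gamma$ of all saddle connections whose forms are proportional to $\ell_\gamma$ is called a {\em collision}. These saddle connections shrink together when the zeros move. We denote by $\ell_\Gamma$ (defined up to sign) and $|\Gamma|$ the form and the length of a shortest one. Let $w(\Gamma)$ be a measurable $\GL^+(2,\R)$-invariant weight taking finitely many values. By \cite{Vee98, EM01} there is a constant $c(w)$ such that
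\begin{equation}\label{eq:SV}
\int_{\cN_1}\sum_\Gamma w(\Gamma)f(|\Gamma|)\,d\nu=c(w)\int_{\R^2}f(|x|)\,dx
\end{equation}
for all bounded $f$ with compact support. Moreover $\sum_{|\Gamma|\le L}w(\Gamma)=c(w)\pi L^2+o(L^2)$ on almost every surface.

Our weights come from a bilinear form $q_\Gamma$ on $\Div$. Cut $X$ along the boundary circles of a small regular neighborhood of the graph $\Gamma\cup\Sigma$. The pieces are the vertices, and the circles are the edges, of a connected graph that we call the {\em network} of $\Gamma$. We orient each edge away from $\Gamma\cup\Sigma$. A circle $e$ crosses $2\kappa_e$ germs of separatrices parallel to $\Gamma$, where $\kappa_e\ge1$ (see \textsection\ref{subsec:collisions}). We give $e$ the resistance $1/\kappa_e$. Let $I_e(D)$ be the electrical current through $e$ when a current $D_i$ is injected at the vertex containing $z_i$, for each $i$. We set
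$$
q_\Gamma(D,D'):=\sum_{i}\frac{D_iD'_i}{\theta_i}-\sum_e\frac{I_e(D)I_e(D')}{\kappa_e},\qquad q_\Gamma(D):=q_\Gamma(D,D).
$$
The second sum vanishes if $D$ or $D'$ has degree zero on each component of $\Gamma\cup\Sigma$.

Finally, let $\eta_D$ be the differential with at most simple poles at the $z_i$, residues $D_i$, and imaginary periods. Write $(\alpha,\beta)=\frac{\imath}{2}\int_X\alpha\wedge\bar\beta$, and define a holomorphic $1$-form $\beta_{v,D}$ by
\begin{equation}\label{eq:beta}
(\alpha,\beta_{v,D})=\sum_i v_i\,\res_{z_i}\frac{\eta_D\,\alpha}{\omega}\qquad\text{for all holomorphic }\alpha.
\end{equation}
This form is the derivative in the direction $v$ of the Abel-Jacobi image of $D$ (cf. Proposition~\ref{prop:variation}). We decompose it as $\beta^H_{v,D}+\beta^\perp_{v,D}$ according to $H^1(X)=H\oplus H^\perp$.

\begin{Theorem}\label{th:main}
Let $\cN$ be any orbit closure. Choose a basis $v^1,\dots,v^k$ of $Z$ and divisors $D^1,\dots,D^k\in\Div$ with $D^a\cdot v^b=\delta_{ab}$. For a collision $\Gamma$ put $D_\Gamma:=\sum_a\ell_\Gamma(v^a)D^a$. Then for all $v\in Z$ and $D\in\Div$ we have
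\begin{equation}\label{eq:main}
c\big(\ell_\Gamma(v)\,q_\Gamma(D,D_\Gamma)\big)=(N-1)\,D\cdot v+R(v,D),
\end{equation}
where $R$ is the absolutely convergent integral
$$
R(v,D):=\sum_{a=1}^k\int_{\cN_1}\Re\Big[(\beta^\perp_{v,D},\beta^\perp_{v^a,D^a})+(\beta^\perp_{v^a,D},\beta^\perp_{v,D^a})\Big]d\nu .
$$
\end{Theorem}

The remainder $R$ vanishes when the Abel-Jacobi images of the $D^a$ move only in the directions of $H$. In that case \eqref{eq:main} is a system of explicit linear equations between Siegel-Veech constants. Here are two instances.

\begin{Corollary}\label{cor:strata}
Let $\cN$ be a component of a stratum, or the locus of canonical double covers of a component of a stratum of quadratic differentials that are not squares. For $v\in Z$, normalized by $\sum\theta_iv_i=0$, we have
$$
c\big(\ell_\Gamma(v)^2\big)=(N-1)\sum_i\theta_iv_i^2 .
$$
In the first case this says that the constant counting homology classes of saddle connections from $z_i$ to $z_j$ is $\theta_i\theta_j$, for all $i\ne j$.
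\end{Corollary}

The last assertion is the formula of \cite{CMSZ20}. Thus Theorem~\ref{th:main} extends that formula to all orbit closures.

If the field of definition $K$ of $\cN$ is larger than $\Q$, the Galois conjugates of $H$ contribute to $R$. In rel one we can account for them exactly. Let $H^0$ be the orthogonal complement of the sum of all the conjugates of $H$, and $\beta^0_{v,D}$ the component of $\beta_{v,D}$ in $H^0$.

\begin{Theorem}\label{th:rel:one}
Let $\cN$ have rank $r$ and rel one. Let $D\in\Div$ have rational coefficients, and let $v\in Z$ satisfy $D\cdot v=1$. Then $C:=c\big(\ell_\Gamma(v)^2q_\Gamma(D)\big)$ is a totally positive element of $K$, and
$$
\Tr_{K/\Q}\Big(\frac1C\Big)\le\frac1{2r}.
$$
Equality holds if and only if $\beta^0_{v,D}$ vanishes identically on $\cN$.
\end{Theorem}

\begin{Corollary}\label{cor:two:zeros}
Let $\cN\subset\Omega\cM_g(m_1,m_2)$ have rank $r$ and rel one, and put $d=[K:\Q]$. Let $c_{12}$ be the constant counting holonomy vectors of saddle connections from $z_1$ to $z_2$, without multiplicity. Then $c_{12}$ is a totally positive element of $K$, and the harmonic mean $\mathrm{hm}(c_{12})$ of its $d$ conjugates satisfies the following.
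\begin{itemize}
\item[$\bullet$] We have $\displaystyle\mathrm{hm}(c_{12})\ge\frac{rd}{g}\,(m_1+1)(m_2+1)$, with equality if $rd=g$.
\item[$\bullet$] If $\cN$ is a component of a Prym eigenform locus of non-square discriminant, and the Prym involution exchanges the zeros, then $\mathrm{hm}(c_{12})=2(m_1+1)$.
\end{itemize}
\end{Corollary}

For $m_1=1$ and $m_1=2$ the second item gives the numbers $4$ and $6$ above. For each component of a non-square Prym eigenform locus in $\Omega\cM_4(3,3)$ or $\Omega\cM_5(4,4)$ it gives $8$ or $10$ respectively, whatever the discriminant.

\subsection{Strategy}
The regularized electrostatic energy $\cE_D$ of the divisor $D$ is a function on $\cN$. Its Laplacian in the direction $v$ is a multiple of $\|\beta_{v,D}\|^2$, and near a collision it behaves like $-q_\Gamma(D)\ln|\Gamma|$. Integrating by parts along the leaves of the kernel foliation, we obtain
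$$
c\big(\ell_\Gamma(v)^2q_\Gamma(D)\big)=2\int_{\cN_1}\|\beta_{v,D}\|^2d\nu .
$$
The main step is to evaluate the part of such integrals that comes from $H$. Harmonic forms lift $H$ to the tangent space of $\cN$, so $\Re\beta^H_{v,D}$ can itself be viewed as a vector field. The relevant combination of Hodge products turns out to be its divergence, up to a derivative along the kernel foliation. The derivative of the area along this vector field is the constant $D\cdot v$. The factor $N-1$ then comes from the homogeneity of the affine measure.

For Theorem~\ref{th:rel:one} we show in addition that the integrals attached to the conjugates of $H$ are, up to a common factor, conjugate algebraic numbers.

\subsection{Remarks and related works}\hfill
\begin{itemize}
\item[(i)] Producing a Siegel-Veech constant as the boundary term of a Laplacian is the idea of \cite{EKZ14}, where it is applied along $\SL(2,\R)$-orbits. The formulas of \textsection\ref{sec:variation} are of Rauch type (see \cite{KK09}), and $\cE_D$ is an archimedean height pairing (see \cite{Hai13}). Kirchhoff's laws for degenerating differentials with imaginary periods were established in \cite{GKN19}. We prove the versions that we need.

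\item[(ii)] In \textsection\ref{sec:rel:one} we express $\nu$ through the curvature of the Hodge norm and a closed form built from a relative period. This is the point of view of Nguyen's form $\Theta$ in \cite{Ng25}, which was our starting point. For cylinders, an intersection formula on orbit closures of rel zero is given in \cite{CGM25}; see also the survey \cite{CM26}.

\item[(iii)] The proof of Corollary~\ref{cor:strata} shows that $R=0$, for anti-invariant $D^a$, on every orbit closure of double covers for which $H$ is the whole anti-invariant cohomology. This includes the rank two hypersurfaces in $\cQ(2^4)$, $\cQ(4,2,2)$ and $\cQ(6,2)$ found in \cite{Con26}.

\item[(iv)] Our results have limits. They concern weighted sums over configurations, so they do not separate the three constants of \cite{Ng26}, and they say nothing about cylinders. They do not decide when $c_{12}$ is rational. For $k\ge2$ we do not determine the value or the sign of $R$ in general.
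\end{itemize}

\subsection{Outline}
In \textsection\ref{sec:prelim} we state the results that we quote. The variational formulas are proved in \textsection\ref{sec:variation}, and the estimates near the boundary in \textsection\ref{sec:estimates}. The two integrations by parts occupy \textsection\ref{sec:Hodge} and \textsection\ref{sec:tangent}, where Theorem~\ref{th:main} is proved. Theorem~\ref{th:rel:one} is proved in \textsection\ref{sec:rel:one}.

\subsection{Notation and convention}
We write $A$ for the area, $\sys$ for the length of a shortest saddle connection, and $\langle e,e'\rangle=\int_Xe\wedge e'$. For $v\in Z$, the family of surfaces with periods $[\omega]+tv$, $t=x+\imath y$, defines the derivatives $\partial_v=\partial/\partial t$, $\bar\partial_v$, $\partial^x_v$ and $\partial^y_v$. Implicit constants may depend on $\cN$ and on the vectors and divisors under consideration. We replace $\cN$ by a finite cover of its normalization that is a connected manifold carrying a family of curves. This does not change averages.

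\section{Preliminaries}\label{sec:prelim}
\subsection{Orbit closures}
We use the following results.
\begin{itemize}
\item[(P1)] \cite{EM18, EMM15, AEM17} The space $H$ is symplectic. The measure $dm=A^{N-1}dA\,d\nu$ on $\cN$ is locally a Lebesgue measure on $V\otimes\C$. Since $\cN$ is properly immersed, the sets $\{\sys\ge\eps\}\subset\cN_1$ are compact.

\item[(P2)] \cite{Wri14, Fil16a, Fil16b} The manifold $\cN$ is a quasi-projective variety and $K$ is totally real. There is an orthogonal splitting of variations of Hodge structure $H^1=\bigoplus_{\sigma}H^\sigma\oplus H^0$, where $\sigma$ runs over the embeddings of $K$ and $H^{\rm id}=H$. For $a\in K$, the endomorphism acting by $\sigma(a)$ on $H^\sigma$ and by zero on $H^0$ is rational.

\item[(P3)] \cite{Fil16b} The space $V$ is a mixed Hodge substructure of $H^1(X,\Sigma)$. Equivalently, for $e\in H$ the relative class $\hat e$ of the harmonic form representing $e$ belongs to $V$.

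\item[(P4)] \cite{Doz23} The set of surfaces in $\cN_1$ having saddle connections of lengths at most $\eps_1,\dots,\eps_j$, with linearly independent forms on $V$, has measure $O(\eps_1^2\cdots\eps_j^2)$. We only need $j\le2$.

\item[(P5)] \cite[Th.~5.1]{EM01} There is $L_0>0$ such that a surface of area one in the stratum has $O(\sys^{-3/2})$ saddle connections of length at most $L_0$.
\end{itemize}

\subsection{Collisions}\label{subsec:collisions}
The saddle connections in a collision $\Gamma$ are parallel, so they form a finite embedded graph. The form of a closed path in $\Gamma$ is a multiple of $\ell_\Gamma$ and vanishes on $Z$. Hence {\em every closed path in $\Gamma$ has zero period}. If $\kappa_e$ were zero, the circle $e$ would be homotopic to a straight closed path in $\Gamma$, which has non-zero period. Therefore $\kappa_e\ge1$.

For $\gamma$ going from $z_i$ to $z_j$ and $v\in Z$ we have $\ell_\gamma(v)=v_j-v_i$. It follows that the ratios of lengths in a collision belong to a finite set depending only on $\cN$. There are also finitely many possible networks. Thus all the weights in the introduction take finitely many values.

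\section{Variational formulas}\label{sec:variation}
Fix $D\in\Div$. Let $g_D$ be the real harmonic function on $X\setminus\Sigma$, defined up to a constant, with $2\partial g_D=\eta_D$. Near $z_i$ put $w_i:=\int_{z_i}\omega$. Then
$$
g_D=\frac{D_i}{\theta_i}\ln|w_i|+a_i+o(1),\qquad\text{and we define}\qquad \cE_D:=\sum_iD_ia_i .
$$
Choose a real relative cycle $\gamma_D$ with boundary $D$. Define $B_D\in H^1(X,\R)$ by $\langle e,B_D\rangle=\int_{\gamma_D}e$ for all real harmonic forms $e$. This is the Abel-Jacobi image of $D$ in flat real coordinates. Changing $\gamma_D$ adds a flat vector to $B_D$, so the derivatives of $B_D$ are globally defined. Both $\cE_D$ and $B_D$ are smooth in period coordinates.

\begin{Lemma}\label{lm:reciprocity}
Let $u$ be a complex harmonic function on $X\setminus\Sigma$. Assume that $u=\phi_i+u_i$ near $z_i$, with $\phi_i$ meromorphic and $u_i$ harmonic across $z_i$. Then $\bar\partial u$ is antiholomorphic on $X$, and for all holomorphic $\alpha$
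$$
\sum_iD_iu_i(z_i)=-\sum_i\res_{z_i}(\phi_i\eta_D),\qquad \int_X\bar\partial u\wedge\alpha=-2\pi\imath\sum_i\res_{z_i}(\phi_i\alpha).
$$
\end{Lemma}
\begin{proof}
The form $u\,\partial g_D+g_D\,\bar\partial u$ is closed on $X\setminus\Sigma$, so its integrals over small circles about the $z_i$ add up to zero. Since $\bar\partial u=\bar\partial u_i$ is smooth, the second term contributes nothing as the circles shrink. This gives the first equality. The second is Stokes' formula for $u\alpha$.
\end{proof}

\begin{Proposition}\label{prop:variation}
For $v\in Z$ we have
\begin{gather}
\partial_v\cE_D=\frac12\sum_iv_i\,\res_{z_i}\frac{\eta_D^2}{\omega},\qquad \bar\partial_v\partial_v\cE_D=\pi\|\beta_{v,D}\|^2,\label{eq:dE}\\
\partial^x_vB_D=\Im\beta_{v,D},\qquad\partial^y_vB_D=-\Re\beta_{v,D}.\label{eq:dB}
\end{gather}
\end{Proposition}
\begin{proof}
The surface with periods $[\omega]+tv$ agrees with $(X,\omega)$ outside small discs about the zeros, and its flat coordinate centered at $z_i$ is $w_i-tv_i$. We differentiate at $t=0$ using this identification. In an annulus about $z_i$,
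$$
g_D=\frac{D_i}{\theta_i}\ln|w_i-tv_i|+a_i(t)+\Re\sum_{j\ge1}a_{ij}(t)(w_i-tv_i)^{j/\theta_i}.
$$
Hence $u:=\partial_tg_D$ extends to a function as in Lemma~\ref{lm:reciprocity}, with $\phi_i=-v_i\eta_D/(2\omega)$ and $u_i(z_i)=\partial_ta_i$. The first equality of the lemma gives $\partial_v\cE_D$.

Since $g_D$ is real, $\partial_{\bar t}\eta_D=2\,\ol{\bar\partial u}$. This form is holomorphic, and by the second equality of the lemma
$$
(\alpha,\partial_{\bar t}\eta_D)=-\imath\int_X\bar\partial u\wedge\alpha=\pi\sum_iv_i\,\res_{z_i}\frac{\eta_D\alpha}{\omega}.
$$
So $\partial_{\bar t}\eta_D=\pi\beta_{v,D}$. The residues in $\partial_v\cE_D$ are integrals over fixed circles. Differentiating them and using \eqref{eq:beta}, we get the second formula in \eqref{eq:dE}.

Now let $F_t$ be a multivalued primitive of the harmonic form in a fixed real class $e$. Then $\partial_tF_t$ is single-valued. It satisfies the hypothesis of the lemma with $\phi_i=-v_ie^{1,0}/\omega$ and $u_i(z_i)=\partial_t(F_t(z_i))$. Therefore
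$$
\partial_t\langle e,B_D\rangle=(e^{1,0},\beta_{v,D})=\frac{\imath}{2}\langle e,\ol{\beta_{v,D}}\rangle .
$$
Thus $\partial_vB_D=\frac{\imath}{2}\ol{\beta_{v,D}}$, which is equivalent to \eqref{eq:dB}.
\end{proof}

For holomorphic forms we have $\langle\Re\beta',\Im\beta\rangle=\Re(\beta,\beta')$. So \eqref{eq:dB} implies
\begin{equation}\label{eq:sympl}
\langle\partial^x_vB_D,\partial^y_{v'}B_{D'}\rangle=\Re(\beta_{v,D},\beta_{v',D'}).
\end{equation}
By (P2), formulas \eqref{eq:dB} and \eqref{eq:sympl} also hold for the components in $H^\sigma$ and in $H^0$.

\section{Estimates near the boundary}\label{sec:estimates}
In this section all surfaces belong to $\cN_1$. For $0<\eps\ll\delta\ll1$ put $\cS_\eps:=\{\eps\le\sys\le2\eps\}$. Let $\cG_{\eps,\delta}\subset\cS_\eps$ be the set of surfaces on which all saddle connections of length at most $\delta$ have proportional forms. Let $\cG'_{\eps,\delta}\subset\cG_{\eps,\delta}$ be the subset where these saddle connections belong to a collision. By (P4),
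\begin{equation}\label{eq:measures}
\nu(\cS_\eps)=O(\eps^2),\qquad\nu(\cS_\eps\setminus\cG_{\eps,\delta})=O(\eps^2\delta^2).
\end{equation}
The symbol $o(\cdot)$ refers to $\eps\to0$ with $\delta$ fixed, uniformly on the set in question.

\subsection{A gradient bound}
Let $\rho(p)$ be the radius of the largest embedded flat disc in $X\setminus\Sigma$ centered at $p$. A flat disc that fails to embed produces a closed geodesic shorter than its diameter. Hence $\rho\ge\min(\dist(\cdot,\Sigma),\sys/2)$. On $\cG'_{\eps,\delta}$ there is no closed regular geodesic of length at most $\delta$, because the boundary of its cylinder would be a closed path of non-zero period in the collision. So on $\cG'_{\eps,\delta}$ we have $\rho\ge\min(\dist(\cdot,\Sigma),\delta/2)$.

\begin{Lemma}\label{lm:gradient}
We have $|\eta_D/\omega|=O(1/\rho)$. In particular $|\partial_v\cE_D|=O(1/\sys)$.
\end{Lemma}
\begin{proof}
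A regular level set of $g_D$ separates the points with $D_i>0$ from those with $D_i<0$. The integral of $|{*}dg_D|$ over it is therefore $\pi\sum|D_i|$. Let $G$ be a primitive of $\eta_D$, with real part $g_D$, on the disc of radius $\rho(p)$ about $p$. By Bloch's theorem, $G$ maps a subdomain biholomorphically onto a disc of radius $\rho(p)|G'(p)|/4$. A vertical chord of this disc corresponds to an arc of a level set, on which the integral of $|{*}dg_D|$ is the length of the chord. Hence $\rho(p)|G'(p)|=O(1)$.

For the second claim, compute the residues in \eqref{eq:dE} on circles of radius $\sys/4$.
\end{proof}

\subsection{Forms in the tangent part}
Let $X_T$ be the neighborhood of $\Sigma$ of radius $T\cdot\sys$. Define
$$
\zeta_T:=\sup\{\|\alpha\|_{L^2(X_T)},\ \alpha\in H\otimes\C\text{ holomorphic},\ \|\alpha\|=1\}\le1 .
$$

\begin{Lemma}\label{lm:no:concentration}
For each $T\ge1$ we have $\zeta_T=o(1)$ on $\cG_{\eps,\delta}$.
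\end{Lemma}
\begin{proof}
Take a sequence of surfaces in $\cG_{\eps_j,\delta}$ with $\eps_j\to0$, and holomorphic forms $\alpha_j\in H\otimes\C$ of norm one. Rescale so that $\sys=1$, and take $z_i$ as base point. Along a subsequence, the pointed surfaces converge to a complete translation surface $Y$ with finitely many cone points, and the $\alpha_j$ converge on compact sets to a square integrable holomorphic form $\alpha$. It is enough to show that $\alpha=0$.

Being complete with finite total curvature, $Y$ is conformally a compact surface $\ol Y$ minus finitely many points. The form $\alpha$ extends holomorphically to $\ol Y$. A loop in $Y$ based at $z_i$ is homotopic to a chain of saddle connections. These are limits of saddle connections whose lengths, before rescaling, are $O(\eps_j)$. So for large $j$ a fixed finite set of generators of $H_1(Y)$ gives linear forms on $H$ that are real multiples of a single one. The periods of $\alpha_j$ on these generators thus lie on a real line in $\C$, and the same holds for $\alpha$. A holomorphic form on a compact surface with this property is zero.
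\end{proof}

Let $B^H_D$ be the component of $B_D$ in $H$. By (P3) each $e\in H$ gives a real tangent vector $\hat e$ to $\cN$, which changes $\Re\omega$ only. We denote by $P_e$ the derivative along it, and define a function on $\cN$ by
$$
W_D:=\mathrm{trace}\big(H\to H,\ e\mapsto P_eB^H_D\big).
$$

\begin{Lemma}\label{lm:flux}
Let $\gamma$ be a shortest saddle connection.
\begin{itemize}
\item[(a)] The period $\int_\gamma\beta^H_{v,D}$ is $O(1/\eps)$ on $\cS_\eps$ and $o(1/\eps)$ on $\cG_{\eps,\delta}$.
\item[(b)] The function $W_D$ is $O(1/\eps)$ on $\cS_\eps$ and $o(1/\eps)$ on $\cG'_{\eps,\delta}$.
\end{itemize}
\end{Lemma}
\begin{proof}
(a) Compute the residues in \eqref{eq:beta} on circles of radius $\sys/4$. Lemma~\ref{lm:gradient} and the mean value inequality give $\|\beta^H_{v,D}\|=O(\zeta_1/\eps)$. Since $\gamma$ is shortest, the distance from a point of $\gamma$ to $\Sigma$ is realized along $\gamma$. So $\gamma$ is covered by boundedly many flat or conical discs whose doubles are embedded discs. Hence $|\int_\gamma\alpha|=O(\|\alpha\|)$ for all holomorphic $\alpha$. We conclude by Lemma~\ref{lm:no:concentration}.

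(b) Using a symplectic basis of $H$ that is orthonormal for the Hodge norm, we see that it suffices to bound $P_e\langle e',B_D\rangle$ for harmonic forms $e,e'\in H$ of norm one. Let $F_i$ be the local primitive of $e$ vanishing at $z_i$. Let $\psi_i$ be a cutoff function equal to $1$ on the disc of radius $\sys/8$ about $z_i$, supported in the disc of radius $\sys/4$, with gradient $O(1/\sys)$. The form $e_0:=e-\sum d(\psi_iF_i)$ represents $\hat e$ and vanishes on $X_{1/8}$. It equals $e$ outside $X_{1/4}$, and $\|e_0\|_{L^2(X_1)}=O(\|e\|_{L^2(X_1)})$.

The flat structures $\omega+te_0$, $t\in\R$, form a path tangent to $\hat e$. The derivative $\dot*$ of the Hodge star is $O(|e_0|/|\omega|)$ pointwise. The harmonic form in the class of $e'$ has derivative $df$, where $d{*}df=-d(\dot*e')$. By Green's formula,
$$
2\pi\,\big|P_e\langle e',B_D\rangle\big|=2\pi\Big|\sum_iD_if(z_i)\Big|=\Big|\int_Xdg_D\wedge\dot*e'\Big|=O\Big(\int_X\frac{|e_0|\,|e'|}{\rho}\Big).
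$$
Since $\rho\ge\eps/8$ on the support of $e_0$, this is $O(1/\eps)$. On $\cG'_{\eps,\delta}$ we have $\rho\ge T\eps$ outside $X_T$ as soon as $T\eps\le\delta/2$. The last integral is then $O(\zeta_T^2/\eps+1/(T\eps))$. We let $\eps\to0$ and then $T\to\infty$.
\end{proof}

\subsection{The energy near a collision}
\begin{Lemma}\label{lm:collision}
On $\cG'_{\eps,\delta}$, let $\Gamma$ be the short collision. Then
$$
\partial_v\cE_D=-\frac{\ell_\Gamma(v)\,q_\Gamma(D)}{2\,\ell_\Gamma(\omega)}+o(1/\eps).
$$
\end{Lemma}
\begin{proof}
We first describe the surface. All the edges of $\Gamma$ have length $O(\eps)$. The $\delta/4$-neighborhood of $\Gamma\cup\Sigma$ is a regular neighborhood. Otherwise there would be an arc of length at most $\delta/2$, with endpoints on $\Gamma\cup\Sigma$, that is not homotopic into it. Sliding its endpoints to zeros and pulling it tight would give a saddle connection of length less than $\delta$ outside $\Gamma$.

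Let $\Gamma_j$ be a component of $\Gamma\cup\Sigma$. On its neighborhood $\omega=df$ for a single-valued function $f$, which we normalize to vanish at one zero in $\Gamma_j$. There is a constant $C_0\geq 1$ such that $|f|$ and $\dist(\cdot,\Gamma_j)$ differ by at most $C_0\eps$. The set $\{2C_0\eps<|f|<\delta/8\}$ is therefore a union of annuli $A_e$, one for each edge $e$ of the network at $\Gamma_j$. On $A_e$, the map $f$ is a covering of degree $\kappa_e$ of a round annulus.

Next we find the periods of $\eta_D$ around these annuli. Let $\xi$ be a coordinate on $A_e$ with $\xi^{\kappa_e}=f$. Write
$$
\eta_D=(J_e+\phi_e(\xi))\frac{d\xi}{\xi},
$$
where $J_e\in\R$ and the Laurent series of $\phi_e$ has no constant term. By Lemma~\ref{lm:gradient}, $J_e$ and $\phi_e$ are bounded. The modulus of $A_e$ tends to infinity, so $\phi_e=o(1)$ on its middle circle.

By the residue theorem, the $J_e$ satisfy Kirchhoff's current law with sources $D_i$. The mean value of $g_D$ increases across $A_e$ by $(J_e/\kappa_e)\ln(1/\eps)+O_\delta(1)$. On the other hand, $g_D$ has oscillation $O_\delta(1)$ on each component of the complement of $X_{1/4}\cup\bigcup_eA_e$. Indeed, by an area count, such a component is covered by $O_\delta(1)$ discs of radius at most $\rho/2$ at their centers, and Lemma~\ref{lm:gradient} applies. Hence the signed sum of the $J_e/\kappa_e$ along any simple cycle of the network is $o(1)$. This is Kirchhoff's voltage law up to $o(1)$, so $J_e=I_e(D)+o(1)$.

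Finally put $r_i:=\res_{z_i}(\eta_D^2/\omega)$. We have $\res_{z_i}(f\eta_D^2/\omega)=f(z_i)r_i+D_i^2/\theta_i$. Integrate $\eta_D^2/\omega$ over the outer circles of the annuli around $\Gamma_j$, and $f\eta_D^2/\omega$ over their middle circles. We get
$$
\sum_{z_i\in\Gamma_j}r_i=O_\delta(1),\qquad \sum_{z_i\in\Gamma_j}\Big(f(z_i)r_i+\frac{D_i^2}{\theta_i}\Big)=\sum_{e\text{ at }\Gamma_j}\frac{I_e(D)^2}{\kappa_e}+o(1).
$$
All paths in $\Gamma_j$ have forms proportional to $\ell_\Gamma$. So $v_i-f(z_i)\ell_\Gamma(v)/\ell_\Gamma(\omega)$ takes the same bounded value at all $z_i\in\Gamma_j$. Substituting in \eqref{eq:dE} and summing over $j$ proves the lemma.
\end{proof}

\section{Siegel-Veech constants as Hodge integrals}\label{sec:Hodge}
Fix a smooth non-decreasing function $\chi$ equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. The function $\chi_\eps:=\chi\big(\sys/(\eps\sqrt A)\big)$ is locally Lipschitz, and has compact support on $\cN_1$. Almost everywhere, the derivative of $\sys$ is that of $|\ell_\gamma(\omega)|$ for a shortest saddle connection $\gamma$.

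\begin{Proposition}\label{prop:Hodge}
The function $\|\beta_{v,D}\|^2$ is integrable on $\cN_1$, and
\begin{equation}\label{eq:Hodge}
c\big(\ell_\Gamma(v)^2q_\Gamma(D)\big)=2\int_{\cN_1}\|\beta_{v,D}\|^2d\nu .
\end{equation}
\end{Proposition}
\begin{proof}
The vector fields $\partial^x_v,\partial^y_v$ preserve $A$ and $m$, hence $\nu$. By \eqref{eq:dE},
$$
\pi\int_{\cN_1}\chi_\eps\|\beta_{v,D}\|^2d\nu=\int_{\cN_1}\Psi_\eps\,d\nu,\qquad\Psi_\eps:=-\bar\partial_v\chi_\eps\cdot\partial_v\cE_D .
$$
The function $\Psi_\eps$ is supported in $\cS_\eps$, and is $O(\eps^{-2})$ by Lemma~\ref{lm:gradient}. We compare it with
$$
\Phi_\eps:=\sum_\Gamma\ell_\Gamma(v)^2q_\Gamma(D)\,\frac{\chi'(|\Gamma|/\eps)}{4\eps|\Gamma|}.
$$
By \eqref{eq:SV}, the integral of $\Phi_\eps$ is $\frac\pi2c(\ell_\Gamma(v)^2q_\Gamma(D))$ for every $\eps$.

Let $\cB$ be the set of surfaces having two saddle connections with non-proportional forms, of lengths at most $2\eps$ and $\delta$ respectively. Outside $\cB\cup\cG'_{\eps,\delta}$ both functions vanish almost everywhere, since $\bar\partial_v\chi_\eps=0$ when $\ell_\gamma(v)=0$. On $\cG'_{\eps,\delta}$ the sum $\Phi_\eps$ has a single term, and
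$$
\bar\partial_v\chi_\eps=\frac{\chi'(|\Gamma|/\eps)}{\eps}\cdot\frac{\ell_\Gamma(v)\ell_\Gamma(\omega)}{2|\Gamma|}.
$$
Lemma~\ref{lm:collision} gives $\Psi_\eps-\Phi_\eps=o(\eps^{-2})$ there. By \eqref{eq:measures}, this contributes $o(1)$ to the integral.

By (P4), the integral of $|\Psi_\eps|$ over $\cB$ is $O(\delta^2)$. The same holds for $|\Phi_\eps|$ on the part of $\cB$ where it has at most one non-zero term. On the rest of $\cB$ there are two saddle connections of length at most $2\eps$ with non-proportional forms. The subset of such surfaces with $s/2\le\sys\le s$ has measure $O(s^2\eps^2)$, and on it $\Phi_\eps=O(\eps^{-2}s^{-3/2})$ by (P5). Summing over $s=2\eps,\eps,\eps/2,\dots$ gives $O(\eps^{1/2})$.

We have shown that $\limsup_{\eps\to0}\int|\Psi_\eps-\Phi_\eps|\,d\nu=O(\delta^2)$. Since $\delta$ is arbitrary, the proposition follows by monotone convergence.
\end{proof}

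Both sides of \eqref{eq:Hodge} are quadratic in $v$ and in $D$. Polarizing in each variable, we obtain
\begin{equation}\label{eq:polarized}
c\big(\ell_\Gamma(v)\ell_\Gamma(v')q_\Gamma(D,D')\big)=\int_{\cN_1}\Re\big[(\beta_{v,D},\beta_{v',D'})+(\beta_{v',D},\beta_{v,D'})\big]d\nu .
\end{equation}

\section{Contribution of the tangent part}\label{sec:tangent}
Let $v^a,D^a,v,D$ be as in Theorem~\ref{th:main}. Consider the function
$$
F:=\sum_a\Re\big[(\beta^H_{v,D},\beta^H_{v^a,D^a})+(\beta^H_{v^a,D},\beta^H_{v,D^a})\big]
$$
on $\cN$. It is integrable on $\cN_1$ by Proposition~\ref{prop:Hodge}, and $A\cdot F$ is invariant under scaling by \eqref{eq:beta}. Our goal is to prove

\begin{Proposition}\label{prop:tangent}
We have $\displaystyle\int_{\cN_1}F\,d\nu=(N-1)\,D\cdot v$.
\end{Proposition}

\subsection{A divergence identity}
Put $u:=\partial^y_vB^H_D=-\Re\beta^H_{v,D}\in H$, and define a vector field on $\cN$ by
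$$
\Xi:=W_D\,\partial^y_v-P_u .
$$

\begin{Lemma}\label{lm:divergence}
We have $\dv_m\,\Xi=F$ and $dA(\Xi)=D\cdot v$.
\end{Lemma}
\begin{proof}
We use as coordinates the absolute class $p+\imath p'\in H\otimes\C$ of $\omega$ and the periods $x_a+\imath y_a=\int_{\gamma_{D^a}}\omega$. Since $D^a\cdot v^b=\delta_{ab}$, we have $\partial/\partial x_a=\partial^x_{v^a}$. Let $(e_j)$ be a flat basis of $H$. Denote by $p_j$, $u_j$, $b_j$ the coordinates of $p$, $u$, $B^H_D$ in this basis, and put $B^a:=B^H_{D^a}$. By the definition of $B^a$,
$$
P_{e_j}=\frac{\partial}{\partial p_j}+\sum_a\langle e_j,B^a\rangle\,\partial^x_{v^a}.
$$
Hence $\dv_m\,P_{e_j}=\sum_a\langle e_j,\partial^x_{v^a}B^a\rangle$. Since $u_j=\partial^y_vb_j$, commuting $P_{e_j}$ with $\partial^y_v$ gives
$$
P_{e_j}u_j=\partial^y_v(P_{e_j}b_j)-\sum_a\langle e_j,\partial^y_vB^a\rangle\,\partial^x_{v^a}b_j .
$$
Now $P_u=\sum_ju_jP_{e_j}$ and $W_D=\sum_jP_{e_j}b_j$. Therefore
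$$
\dv_m\,P_u=\partial^y_vW_D-\sum_a\Big[\langle\partial^x_{v^a}B^a,\partial^y_vB^H_D\rangle+\langle\partial^x_{v^a}B^H_D,\partial^y_vB^a\rangle\Big]=\partial^y_vW_D-F,
$$
where we used \eqref{eq:sympl}. This is the first claim.

The area $A=\langle p,p'\rangle$ is constant along $\partial^y_v$. So by \eqref{eq:beta}
$$
dA(\Xi)=-\langle u,p'\rangle=\langle\Re\beta^H_{v,D},\Im\omega\rangle=\Re(\omega,\beta_{v,D})=\sum_iv_iD_i . \qedhere
$$
\end{proof}

\subsection{Proof of Proposition~\ref{prop:tangent}}
\begin{proof}
Let $\varphi\ge0$ be a non-zero smooth function with compact support in $(0,\infty)$. By Lemma~\ref{lm:divergence},
\begin{equation}\label{eq:by:parts}
\int_\cN\varphi(A)\chi_\eps F\,dm=-(D\cdot v)\int_\cN\varphi'(A)\chi_\eps\,dm-\int_\cN\varphi(A)\,d\chi_\eps(\Xi)\,dm .
\end{equation}
By homogeneity, the last integral is bounded by a constant times $\int_{\cS_\eps}|d\chi_\eps(\Xi)|\,d\nu$. If $\gamma$ is a shortest saddle connection, then almost everywhere on $\cS_\eps$
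$$
d\chi_\eps(\Xi)=O\Big(\frac{|\ell_\gamma(v)W_D|}{\eps}+\frac1\eps\Big|\int_\gamma\beta^H_{v,D}\Big|+1\Big).
$$
By Lemma~\ref{lm:flux} this is $O(\eps^{-2})$. It is $o(\eps^{-2})$ on $\cG_{\eps,\delta}$, because $\ell_\gamma(v)=0$ on $\cG_{\eps,\delta}\setminus\cG'_{\eps,\delta}$. By \eqref{eq:measures}, the last integral in \eqref{eq:by:parts} is $o(1)+O(\delta^2)$ for every $\delta$, so it tends to zero. In the limit we get
$$
\int_0^\infty\varphi A^{N-2}dA\cdot\int_{\cN_1}F\,d\nu=-(D\cdot v)\int_0^\infty\varphi'A^{N-1}dA=(N-1)(D\cdot v)\int_0^\infty\varphi A^{N-2}dA . \qedhere
$$
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}
\begin{proof}
Take $v'=v^a$ and $D'=D^a$ in \eqref{eq:polarized}, and sum over $a$. The left hand side becomes that of \eqref{eq:main}. Since $H$ and $H^\perp$ are orthogonal, the right hand side becomes $\int F\,d\nu+R(v,D)$. We conclude by Proposition~\ref{prop:tangent}.
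\end{proof}

\subsection{Proof of Corollary~\ref{cor:strata}}
\begin{proof}
Let $\gamma$ be a shortest saddle connection of a collision $\Gamma$. For a component of a stratum we have $H^\perp=0$, so $R=0$. Moreover $\Div$ is the dual of $Z$, so $D_\Gamma=\partial\gamma$.

For a locus of double covers with involution $\tau$, the space $V$ is the anti-invariant part of $H^1(X,\Sigma;\R)$. We choose the $D^a$ anti-invariant. If $\alpha$ is an invariant form, then so is $\eta_{D^a}\alpha/\omega$. Its residues pair to zero with any anti-invariant $v'$, so
\begin{equation}\label{eq:anti}
(\alpha,\beta_{v',D^a})=0 .
\end{equation}
Hence $R=0$ again. Here $D_\Gamma=\frac12(\partial\gamma-\partial\tau\gamma)$, and $\tau\gamma\subset\Gamma$.

In both cases $D_\Gamma$ has degree zero on each component of $\Gamma\cup\Sigma$. For $D=\sum\theta_iv_iz_i$ we thus have $q_\Gamma(D,D_\Gamma)=D_\Gamma\cdot v=\ell_\Gamma(v)$, and \eqref{eq:main} is the stated formula.

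In a stratum, a collision is a homology class of saddle connections between two distinct zeros. Let $c_{ij}$ be the constant for $z_i,z_j$. Since $N-1=\sum\theta_i$, the formula reads
$$
\sum_{i<j}c_{ij}(v_i-v_j)^2=\sum_{i<j}\theta_i\theta_j(v_i-v_j)^2 .
$$
Both sides are unchanged when a constant is added to $v$, so this holds on all of $\R^n$. Comparing coefficients gives $c_{ij}=\theta_i\theta_j$.
\end{proof}

\section{Orbit closures of rel one}\label{sec:rel:one}
Assume now that $k=1$. Then $S:=\Pb\cN$ is a smooth quasi-projective variety of dimension $2r$. Let $E$ be the Hodge bundle over $S$, $L\subset E$ the tautological line bundle, and $\vartheta$ the first Chern form of the Hodge norm on $L$.

\subsection{Rationality}
Consider a section of a polarized Abelian scheme over $S$, and let $B$ be a local lift of it to the flat real homology bundle. Its {\em Betti form} is the $2$-form $h(\xi,\xi')=\langle dB(\xi),dB(\xi')\rangle$, where the pairing is the polarization. Let $\ol S$ be a smooth projective compactification of $S$ with simple normal crossing boundary. We use the following facts (Hain, Lear; see \cite[\textsection6]{Hai13} and \cite{Lea90}).
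\begin{itemize}
\item[$\bullet$] The form $h$ is a semi-positive $(1,1)$-form, and $2h$ is the first Chern form of a Hermitian line bundle on $S$.
\item[$\bullet$] A power of this bundle extends to $\ol S$, in such a way that the metric is continuous away from the singular locus of the boundary.
\end{itemize}
The plurisubharmonic local weights of the metric then extend to $\ol S$, and the curvature current puts no mass on the boundary. So $h$ has finite mass, and it defines a closed current on $\ol S$ whose cohomology class is rational.

\begin{Lemma}\label{lm:rational}
The integral $\int_Sh\wedge\vartheta^{2r-1}$ converges absolutely and is rational.
\end{Lemma}
\begin{proof}
After passing to a finite cover, we may choose $\ol S$ so that $E$ extends as the Hodge bundle of a semi-Abelian scheme and $L$ extends as a subbundle. Let $\Omega$ be a K\"ahler form on $\ol S$ with rational class. Let $\psi\le-2$ be the logarithm of a smooth norm of the section defining the boundary. Thus $dd^c\psi$ is bounded on $S$ by a multiple of $\Omega$.

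The Hodge metrics on $\det E$ and $\det(E/L)$ are semi-positive. They differ from smooth metrics by factors bounded by powers of $|\psi|$ (see \cite{Mum77}). Adding the same large multiple of $\Omega$ to their Chern forms, we can write $\vartheta=\alpha_1-\alpha_2$ with
$$
\alpha_j=\Omega_j+dd^c\phi_j\ge0,\qquad \phi_j=O(\ln|\psi|),
$$
where $\Omega_j$ is a K\"ahler form on $\ol S$ with rational class.

We claim that $\int_ST\wedge\alpha_j=\int_ST\wedge\Omega_j$ for every smooth closed positive form $T$ on $S$ of bidimension $(1,1)$ and finite mass. Let $\lambda$ be a smooth non-decreasing function equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,0]$. Write $\lambda=\lambda_1-\lambda_2$ with $\lambda_1,\lambda_2$ smooth, convex, and zero on $(-\infty,-2]$. For $s>0$, the function $\lambda_i(\psi/s)$ has compact support in $S$, so the measure $T\wedge dd^c\lambda_i(\psi/s)$ has total mass zero. By convexity it is bounded below by $-O(1/s)\,T\wedge\Omega$. Its total variation is therefore $O(1/s)$. It follows that
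$$
\int_S\lambda(\psi/s)\,T\wedge dd^c\phi_j=\int_S\phi_j\,T\wedge dd^c\lambda(\psi/s)=O\Big(\frac{\ln s}{s}\Big).
$$
Letting $s\to\infty$ proves the claim.

Consider now the product of $h$ with $2r-1$ forms among $\alpha_1,\alpha_2,\Omega_1,\Omega_2,\Omega$. By the claim and induction on the number of factors $\alpha_j$, its integral is finite and does not change when each $\alpha_j$ is replaced by $\Omega_j$. It is thus an intersection number of rational classes. Expanding $(\alpha_1-\alpha_2)^{2r-1}$ finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{th:rel:one}}
\begin{proof}
Let $*$ stand for an embedding $\sigma$ or for $0$, and let $B_D^*$ be the component of $B_D$ in $H^*$. Put
$$
h_*(\xi,\xi'):=\langle dB^*_D(\xi),dB^*_D(\xi')\rangle,\qquad y_*:=\int_Sh_*\wedge\vartheta^{2r-1}.
$$
Take an affine period chart of $S$ in which one absolute period equals $1$. The area is a non-degenerate Hermitian form in the absolute periods. So $\vartheta^{2r-1}$ is a non-zero constant times $A^{-2r}$ times the Euclidean volume form in the remaining $2r-1$ absolute periods. The image of $\nu$ in $S$ has density proportional to $A^{-2r-1}$ in this chart (compare \cite[\textsection2]{Ng25}). By \eqref{eq:sympl} we have $h_*(\partial^x_v,\partial^y_v)=\|\beta^*_{v,D}\|^2$, and $A\|\beta^*_{v,D}\|^2$ is invariant under scaling. Hence there is a real constant $\mu\ne0$, independent of $*$, such that
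$$
y_*=\mu\int_{\cN_1}\|\beta^*_{v,D}\|^2d\nu .
$$

A multiple of $D$ defines sections of the Abelian schemes associated with $\bigoplus H^\sigma$ and with $H^0$. If $a\in K$ is totally positive, then by (P2) a multiple of $\sum_\sigma\sigma(a)h_\sigma$ is the Betti form of the first section for some polarization. Such elements $a$ span $K$ over $\Q$. By Lemma~\ref{lm:rational}, we get $\sum_\sigma\sigma(a)y_\sigma\in\Q$ for all $a\in K$. The trace form being non-degenerate, there is $y\in K$ such that $y_\sigma=\sigma(y)$ for all $\sigma$. The second section gives $y_0\in\Q$.

Proposition~\ref{prop:tangent}, with $v^1=v$ and $D^1=D$, says that $2\int\|\beta^H_{v,D}\|^2d\nu=N-1=2r$. So $y=r\mu\ne0$. All the conjugates of $y$ are therefore non-zero and have the sign of $\mu$, and $y_0/\mu\ge0$. By Proposition~\ref{prop:Hodge},
$$
C=\frac2\mu\big(\Tr(y)+y_0\big)=2r\cdot\frac{\Tr(y)+y_0}{y}.
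$$
This is a totally positive element of $K$, and
$$
\Tr\Big(\frac{2r}{C}\Big)=\frac{\Tr(y)}{\Tr(y)+y_0}\le1 .
$$
Equality means $y_0=0$, that is $\beta^0_{v,D}\equiv0$.
\end{proof}

\subsection{Proof of Corollary~\ref{cor:two:zeros}}
\begin{proof}
Take $D=z_2-z_1$ and $v=(0,1)$. On almost every surface, the collisions are the maximal families of saddle connections from $z_1$ to $z_2$ with the same holonomy vector. Each of them is connected and contains both zeros, so
$$
\ell_\Gamma(v)^2q_\Gamma(D)=\frac1{\theta_1}+\frac1{\theta_2}=\frac{2g}{\theta_1\theta_2}.
$$
Thus $C=2g\,c_{12}/(\theta_1\theta_2)$, and Theorem~\ref{th:rel:one} gives
$$
\mathrm{hm}(c_{12})=\frac{d}{\Tr(1/c_{12})}\ge\frac{rd}{g}\,\theta_1\theta_2 .
$$
If $rd=g$ then $H^0=0$, so equality holds.

For a Prym eigenform locus of non-square discriminant we have $r=1$, $d=2$, and $H^0$ is the invariant cohomology of the Prym involution. If the zeros are exchanged, then $D$ and $v$ (modulo constants) are anti-invariant. The computation \eqref{eq:anti} shows that $\beta^0_{v,D}=0$, so equality holds again. Since $\theta_1=\theta_2=g$, we obtain $\mathrm{hm}(c_{12})=2\theta_1$.
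\end{proof}

\end{document}
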